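\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\om}{\omega}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
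\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Hyperpencils from eigenstates of the Bochner Laplacian]
{Hyperpencils on symplectic manifolds from eigenstates of the Bochner Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gompf's conjecture that large multiples of an integral symplectic form
are induced by hyperpencils. Hence a closed manifold of any even dimension is
symplectic if and only if it carries a hyperpencil. The same construction
presents every closed symplectic manifold as a branched covering of a complex
projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

A projective manifold of dimension $n$ can be studied through its linear
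systems. Two generic sections of a very ample line bundle give a Lefschetz
pencil, $n$ sections give a family of curves over $\CP^{n-1}$, and $n+1$
sections give a finite map onto $\CP^n$. Donaldson \cite{Do96,Do99} carried
hyperplane sections and Lefschetz pencils over to symplectic manifolds, using
approximately holomorphic sections of high powers of a prequantum line bundle.
Auroux showed that symplectic $4$-manifolds are branched coverings of $\CP^2$
\cite{Au00}, and he constructed maps to $\CP^2$ in all dimensions \cite{Au01a}.

Families of curves are special, because the symplectic form can be recovered
from them. Gompf \cite{Go04} introduced hyperpencils for this purpose. He proved
that a hyperpencil on a closed manifold determines a symplectic form up to
isotopy, and he conjectured that every rational symplectic form arises in this
way up to scale. This would characterize the manifolds which admit symplectic
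structures. The conjecture holds in dimension $4$ by Donaldson's work and in
dimension $6$ by Auroux's. To our knowledge it has remained open in every
dimension $2n\geqslant8$.

Generic approximately holomorphic maps to $\CP^m$ are known to exist for all $m$
\cite{Au01b}. The difficulty is that, near a critical point, an arbitrarily
small antiholomorphic error can destroy the complex character of the map. For
$m\leqslant2$ the error is removed by hand, with the normal forms of Morse
points, folds and cusps. For large $m$ the singularities have high corank and
continuous moduli, and no finite list of normal forms exists.

Quantization meets a similar obstacle, since the Cauchy-Riemann equations of an
almost complex structure usually have no solutions. One remedy is to replace
them by the Bochner Laplacian, whose lowest cluster of eigenstates
\cite{GU,MM02} behaves like a space of holomorphic sections \cite{BU,MM08}.
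Ioos, Lu, Ma and Marinescu \cite{ILMM} built the Berezin-Toeplitz calculus on
this space by comparing it, at the scale $p^{-1/2}$, with the Bargmann-Fock
model; see also \cite{KMM,ILMM26} for non-compact manifolds.

In this paper we prove Gompf's conjecture in two steps. We first
choose a generic linear system of these eigenstates. We then work
at the level of symbols. The complexified symbol of the Bochner
Laplacian has a stable manifold which is tangent to the Cauchy-Riemann equations
and is coisotropic, whether or not the almost complex structure is integrable.
It determines a displacement of the manifold inside its complexification. On the
displaced manifold the linear system satisfies a Cauchy-Riemann equation
exactly, whatever its singularities are.

Two earlier ideas lie behind this second step. Boutet de Monvel and Guillemin
\cite{BG} replaced non-integrable Cauchy-Riemann equations by a formally
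involutive system. Stable manifolds of complexified Hamiltonian flows are a
classical tool for operators with symplectic double characteristics, see
Sj\"ostrand \cite{Sj}.

We now give precise statements. All manifolds $X$ are closed, connected and of
dimension $2n\geqslant4$. The Fubini-Study form $\FS$ is normalized so that
lines have area $1$. If $f$ is a smooth map to $\CP^m$, an almost complex
structure $J'$ on its source is called \emph{$(\FS,f)$-compatible} if $f^*\FS$
is $J'$-invariant and $f^*\FS(v,J'v)>0$ whenever $df(v)\neq0$.

\begin{defn}[Gompf \cite{Go04}]\label{d1.1}
A \emph{hyperpencil} on an oriented manifold $X$ consists of a finite set
$B\subset X$ and a smooth map $f:X\setminus B\to\CP^{n-1}$ with the following
properties.
\begin{itemize}
\item[(H1)] Each point of $B$ is the center of an oriented chart in which $f$ is
the projection $\C^n\setminus\{0\}\to\CP^{n-1}$.
\item[(H2)] Each critical point $x$ has a neighborhood with a continuous
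$(\FS,f)$-compatible almost complex structure. Moreover $x$ is \emph{wrapped}:
the limits at $x$ of vectors in $\Ker df_y$, with $y$ regular, span a subspace
of real codimension at most $2$ in $\Ker df_x$.
\item[(H3)] Each fiber $f^{-1}(t)\cup B$ contains finitely many critical points,
and each component of their complement in the fiber meets $B$.
\end{itemize}
\end{defn}

Let $c_f\in H^2(X,\R)$ be the class which restricts to $[f^*\FS]$ on
$X\setminus B$. By \cite[Theorem 2.11]{Go04}, a hyperpencil determines an
isotopy class of symplectic forms on $X$. This class contains every symplectic
form which represents $c_f$ and tames a continuous almost complex structure that
is $(\FS,f)$-compatible on $X\setminus B$ and standard in the charts of (H1).
Our main result is the converse.

\begin{thm}\label{t1.2}
Let $(X,\om)$ be a closed symplectic manifold with $[\om]$ integral. For every
sufficiently large integer $p$, there is a hyperpencil on $X$ whose isotopy
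class of symplectic forms contains $p\,\om$.
\end{thm}

\begin{cor}\label{c1.3}
A closed oriented manifold of dimension $2n\geqslant4$ admits a symplectic form
inducing its orientation if and only if it admits a hyperpencil.
\end{cor}

We deduce Theorem \ref{t1.2} from a result on linear systems of any dimension.
Let $(L,\nabla^L)$ be a Hermitian line bundle with Hermitian connection of
curvature $R^L=-2\pi i\,\om$. Let $J$ be an almost complex structure compatible
with $\om$, and set $g=\om(\cdot,J\cdot)$. We take these data real-analytic,
which is no restriction on $(X,\om)$; see Section \ref{s2}. By \cite{GU,MM02},
the renormalized Bochner Laplacian
$\Delta_p=(\nabla^{L^p})^*\nabla^{L^p}-2\pi np$ satisfies
\begin{equation}\label{1.1}
\Spec(\Delta_p)\subset[-C_L,C_L]\cup[4\pi p-C_L,+\infty)
\end{equation}
for a constant $C_L$. We write $\mH_p\subset\cC^\infty(X,L^p)$ for the span of
the eigensections with eigenvalue in $[-C_L,C_L]$, and $\|\cdot\|_k$ for the
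$\cC^k$-norm defined by the rescaled metric $pg$.

\begin{thm}\label{t1.4}
Let $1\leqslant m\leqslant n$. There are uniformly bounded
$s_p\in\mH_p\otimes\C^{m+1}$ and smooth sections $\wt s_p$ of
$L^p\otimes\C^{m+1}$, with $\|\wt s_p-s_p\|_k\to0$ for all $k$, such that the
following holds for large $p$.
\begin{itemize}
\item[(i)] The section $\wt s_p$ vanishes transversally, along a set $B_p$. We
put $f_p=[\wt s_p]:X\setminus B_p\to\CP^m$.
\item[(ii)] There are a smooth almost complex structure $J_p$ on $X$ and a
smooth $\FS$-compatible complex structure $I_p$ on the vector bundle
$f_p^*T\CP^m$ such that
\begin{equation}\label{1.2}
df_p\circ J_p=I_p\circ df_p\quad\text{on }X\setminus B_p .
\end{equation}
As $p\to\infty$, $J_p\to J$ uniformly. If $m=n-1$, each point of $B_p$ is the
center of a $J_p$-holomorphic chart in which $f_p$ is the projection
$\C^n\setminus\{0\}\to\CP^{n-1}$.
\item[(iii)] Near each critical point of $f_p$ there is a smooth chart $\zeta$
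with values in $\C^n$ such that, in an affine chart of $\CP^m$,
\begin{equation}\label{1.3}
f_p=h(\zeta,\ov{f_p}).
\end{equation}
Here $h(\zeta,a)$ is holomorphic on a product of balls and
$\|\partial_ah\|\leqslant\frac12$. The fibers of $f_p$ are complex analytic in
this chart, and each fiber contains finitely many critical points.
\end{itemize}
\end{thm}

The case $m=n$ extends the existence of Auroux's branched coverings \cite{Au00}
to all dimensions, with \eqref{1.3} in place of the fold and cusp models.

\begin{thm}\label{t1.5}
For $m=n$ and large $p$, the map $f_p:X\to\CP^n$ is smooth and open, and its
fibers are finite. It is a covering of degree $p^n\int_X\om^n$ over the
complement of a closed set of Hausdorff dimension at most $2n-2$. For
$0<\tau\leqslant1$, the form $(1-\tau)f_p^*\FS+\tau p\,\om$ is symplectic and
isotopic to $p\,\om$.
\end{thm}

Section \ref{s2} describes the rescaled limits of eigenstates. In Section
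\ref{s3} we choose the sections $s_p$. In Section \ref{s4} we construct the
stable manifold. Theorem \ref{t1.4} is proved in Section \ref{s5}, and the
remaining statements in Section \ref{s6}.

\section{The generalized Bergman kernel and rescaled limits}\label{s2}

We first recall why the data may be taken analytic, cf.\ \cite{KL}. Give $X$ a
real-analytic structure and an analytic embedding $\iota$ into a Euclidean space
\cite{Gr}. For the induced metric, $\om$ is the sum of a harmonic form, which is
analytic, and an exact form. Approximating a primitive of the latter by an
analytic form and applying Moser's theorem, we may assume that $\om$ is
analytic. Polar decomposition gives an analytic compatible $J$. The local
unitary frames of $L$ with analytic connection form have analytic transition
functions. Thus $\om,J,g,L,\nabla^L$ extend holomorphically to a
complexification $X^\C$ of $X$. We keep the same symbols for the extensions, and
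shrink $X^\C$ when necessary, independently of $p$.

A \emph{frame} at $x\in X$ is a unitary basis of $T_xX$ together with a unit
vector of $L_x$. It defines normal coordinates $Z\in\C^n$ and a trivialization
of $L$ by radial parallel transport. These extend holomorphically to coordinates
$(Z,W)$ on $X^\C$, with $X=\{W=\ov Z\}$, and to a trivialization of $L$. By
compactness, they are defined on a ball whose radius does not depend on the
frame. We call $(z,w)=\sqrt p\,(Z,W)$ the \emph{rescaled chart}. In this chart,
\begin{equation}\label{2.1}
pg\to\sum_jdz_j\,dw_j,\qquad
p\,\om\to\frac i2\sum_jdz_j\wedge dw_j,\qquad
\nabla^{L^p}\to d+\frac\pi2(z\cdot dw-w\cdot dz),
\end{equation}
locally uniformly on $\C^{2n}$ and uniformly in the frame. The dot always
denotes the bilinear product.

From now on, lengths on $X$ are measured with $pg$, and $d_p=\sqrt p\,d$ is the
corresponding distance. Let $P_p(x,y)$ be the kernel of the orthogonal
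projection $P_p$ onto $\mH_p$, with respect to $dv=\om^n/n!$. The
Bargmann-Fock kernel is
\begin{equation}\label{2.2}
\cP(z,z')=\exp\Big(-\frac\pi2\big(|z|^2+|z'|^2-2z\cdot\ov{z'}\big)\Big).
\end{equation}
We use the following two facts. The first is proved in \cite{KMM}. The second is
the leading term of the expansion of \cite{MM08}; see \cite[\S2]{ILMM}.

\begin{thm}\label{t2.1}
There are $c>0$ and constants $C_k$ such that, for large $p$ and all $x,y\in X$,
\begin{equation}\label{2.3}
|P_p(x,y)|_{\cC^k}\leqslant C_k\,p^ne^{-c\,d_p(x,y)} .
\end{equation}
In rescaled charts, $p^{-n}P_p\to\cP$ in
$\cC^\infty_{\mathrm{loc}}(\C^n\times\C^n)$, uniformly in the frame.
\end{thm}

\begin{lemma}\label{l2.2}
Let $s_p\in\mH_p\otimes\C^{m+1}$ be uniformly bounded. Then $\|s_p\|_k$ is
bounded for each $k$, and there are holomorphic sections $\wh s_p$ of
$L^p\otimes\C^{m+1}$ over $X^\C$ with the following property. Every sequence of
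integers $p\to\infty$, with a frame chosen for each $p$, has a subsequence along
which
\begin{equation}\label{2.4}
s_p\to F(z)e^{-\pi|z|^2/2}\ \text{ in }\cC^\infty_{\mathrm{loc}}(\C^n),\qquad
\wh s_p\to F(z)e^{-\pi z\cdot w/2}\ \text{ in }\cC^\infty_{\mathrm{loc}}(\C^{2n})
\end{equation}
in the rescaled charts, for some entire map $F:\C^n\to\C^{m+1}$.
\end{lemma}

\begin{proof}
The bounds follow from $s_p=P_ps_p$ and \eqref{2.3}. By \eqref{2.1} and Ascoli's
theorem, a subsequence converges to a bounded map $\sigma$ on $\C^n$. Theorem
\ref{t2.1} and dominated convergence give $\sigma=\cP\sigma$. So
$\sigma=Fe^{-\pi|z|^2/2}$, where
\begin{equation}\label{2.5}
F(z)=\int_{\C^n}e^{\pi z\cdot\ov{z'}-\pi|z'|^2/2}\,\sigma(z')\,dv(z')
\end{equation}
is entire.

To define $\wh s_p$ we use an approximate projector of the kind appearing in
\cite{Ch}. Near the diagonal of $X\times X$, let $E_0(x,y):L_y\to L_x$ be
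$e^{-\pi d(x,y)^2/2}$ times the parallel transport along the short geodesic.
This is an analytic section of $L\boxtimes L^*$. By Theorem B for real-analytic
manifolds \cite{Ca,Gr}, there is a global analytic section $E_1$ with
$E_1-E_0=O(d(x,y)^3)$. For a large constant $A$, the section
$E=e^{-A|\iota(x)-\iota(y)|^4}E_1$ satisfies $|E|<1$ off the diagonal. Extend
$E$ holomorphically in $x$ and set
\begin{equation}\label{2.6}
\wh s_p(x)=p^n\int_XE(x,y)^{\otimes p}s_p(y)\,dv(y),\qquad x\in X^\C .
\end{equation}

Let $x=(z,w)$ stay in a bounded subset of the rescaled chart at $x_0$. If
$y\in X$ has rescaled coordinate $z'$ and $d(x_0,y)\leqslant\var$, Taylor's
formula gives
\[
p\log E(x,y)=-\frac\pi2\big(z\cdot w+|z'|^2-2z\cdot\ov{z'}\big)
+O\big(p^{-1/2}(1+|z'|)^3\big).
\]
For a small fixed $\var$ this implies $|E^{\otimes p}|\leqslant Ce^{-|z'|^2}$.
The region $d(x_0,y)>\var$ contributes an exponentially small term to
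\eqref{2.6}. Dominated convergence and \eqref{2.5} now give the second limit in
\eqref{2.4} pointwise. The maps $\wh s_p$ are holomorphic and locally bounded,
so all derivatives converge locally uniformly.
\end{proof}

We call any $F$ as in \eqref{2.4} a \emph{rescaled limit} of $(s_p)$. To prove
that a statement holds at all points of $X$ for all large $p$, it suffices to
prove it eventually along every sequence of frames satisfying \eqref{2.4}.
Indeed, a sequence of counterexamples would have such a subsequence. All uniform
statements in Sections \ref{s5} and \ref{s6} are obtained in this way.

\section{Transversality for eigenstates}\label{s3}

In this section we choose $s_p$ so that all rescaled limits are generic. The
result is a version for $\mH_p$ of the estimated transversality of Donaldson and
Auroux \cite{Do96,Au01b}, whose peak sections could also be used at this stage.
We only need to avoid a set of large codimension, and this has a short proof.

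Let $G:(\C^n,0)\to\CP^m$ be a holomorphic germ, written in an affine chart. Let
$\mI_G$ be the ideal of $\cO=\cO_{\C^n,0}$ generated by the components of
$G-G(0)$ and the $m\times m$ minors of $dG$. For an integer $r\geqslant2$
consider the following conditions, which do not depend on the affine chart.
\begin{itemize}
\item[(G1)] $\dim\cO/\mI_G<r$.
\item[(G2)] For each nonzero $v\in\Ker dG_0$, the linear map
$(v_1,v_2)\mapsto d^2G_0(v_1,v)+dG_0(v_2)$ is onto.
\end{itemize}
Under (G1), the fiber of $G$ through $0$ has no critical point near $0$, except
possibly $0$ itself. The part of the next lemma which concerns (G1) is due to
Tougeron \cite{To}.

\begin{lemma}\label{l3.1}
Both conditions depend only on the $r$-jet of $G$. If $r$ is large, the jets
violating one of them form a closed algebraic set of complex codimension at
least $n+1$.
\end{lemma}

\begin{proof}
Let $\km\subset\cO$ be the maximal ideal. If $\dim\cO/(\mI_G+\km^r)<r$, then
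$\mI_G+\km^k=\mI_G+\km^{k+1}$ for some $k<r$, and $\km^k\subset\mI_G$ by
Nakayama's lemma. Hence (G1) fails exactly when
$\dim\cO/(\mI_G+\km^r)\geqslant r$. This rank condition defines a closed
algebraic set $N_r$ of $r$-jets. For $r'>r$, the set $N_{r'}$ lies in the
preimage of $N_r$.

Let $G$ be a polynomial map of degree at most $r$. Put
$G_b=G+\sum_jb_jz_j^{r+1}$ with $b_j\in\C^m$. The map $(z,b)\mapsto G_b(z)$ is a
submersion where $z\neq0$. By Sard's theorem, for some $b$ the point $G(0)$ is a
regular value of $G_b$ on $\C^n\setminus\{0\}$, and then
$\dim\cO/\mI_{G_b}<\infty$. Apply this to one point of each irreducible
component of $N_r$. We find that, for large $r'$, the set $N_{r'}$ contains no
component of the preimage of $N_r$. So the codimension of $N_r$ tends to
infinity.

Condition (G2) fails exactly when there are a vector $v\ne0$ and a covector
$\xi\ne0$ with
\[
dG_0(v)=0,\qquad \xi\circ dG_0=0,\qquad \xi\circ d^2G_0(\cdot,v)=0 .
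\]
For fixed $([v],[\xi])\in\CP^{n-1}\times\CP^{m-1}$ these are $(m+n-1)+n$
independent linear equations. The union of their solution spaces is therefore
closed algebraic, of codimension at least $n+1$.
\end{proof}

Fix such an $r$. Let $\mJ$ be the space of polynomial maps $\C^n\to\C^{m+1}$ of
degree at most $r$, with a $U(n)$-invariant Hermitian norm. Let
$\Sigma\subset\mJ$ be the union of
\[
\{F:\ F(0)=0,\ dF_0\text{ is not onto}\}
\]
and of the closure of the set of those $F$ for which $F(0)\neq0$ and $[F]$
violates (G1) or (G2). The first set has codimension $n+1$. The map sending $F$
to the $r$-jet of $[F]$ is a submersion. By Lemma \ref{l3.1}, $\Sigma$ is an
algebraic set of codimension at least $n+1$. It is invariant under $U(n)$ and
under multiplication by nonzero scalars.

\begin{prop}\label{p3.2}
There are uniformly bounded $s_p\in\mH_p\otimes\C^{m+1}$ such that no rescaled
limit of $(s_p)$ has its $r$-jet at $0$ in $\Sigma$.
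\end{prop}

\begin{proof}
For a section $s$ and a frame $e$ at $x$, let $j_e(s)\in\mJ$ be the part
holomorphic in $z$ of the $r$-th Taylor polynomial of $e^{\pi|z|^2/2}s$ in the
rescaled chart. The number $\delta_s(x)=\dist(j_e(s),\Sigma)$ does not depend on
$e$. The Taylor coefficients of $s$ are its symmetrized covariant derivatives at
$x$. Comparing frames by parallel transport for a unitary connection, we see
that $j_e(s)$ and $\delta_s$ vary by at most $C\|s\|_{r+1}\,d_p(x,x')$ between
two points $x$ and $x'$.

For $q\in\mJ$, let $\sigma_{e,q}$ be the image under $P_p$ of the section which
equals $q(z)e^{-\pi|z|^2/2}$ for $|z|\leqslant1$ in the rescaled chart of $e$,
and zero elsewhere. By \eqref{2.3},
\begin{equation}\label{3.1}
|\sigma_{e,q}(y)|_{\cC^k}\leqslant C_k|q|\,e^{-c\,d_p(x,y)} .
\end{equation}
For each multi-index $\alpha$ we have
\[
\int_{|z'|\leqslant1}e^{\pi z\cdot\ov{z'}}z'^\alpha e^{-\pi|z'|^2}dv(z')
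=c_\alpha z^\alpha,\qquad c_\alpha>0 .
\]
By Theorem \ref{t2.1}, the map $q\mapsto j_e(\sigma_{e,q})$ thus converges to an
automorphism of $\mJ$. Hence there is $\rho\in(0,1)$ such that, for large $p$,
the map $q\mapsto j_{e'}(\sigma_{e,q})$ has a uniformly bounded inverse for all
frames $e'$ within distance $\rho$ of $x$.

Take a maximal $\rho$-separated set $\{x_\nu\}$ in $(X,d_p)$, with a frame
$e_\nu$ at each point. A ball of radius $R\geqslant1$ contains at most $CR^{2n}$
of these points. Let $q_\nu$ be independent random variables, uniform in the
unit ball of $\mJ$. For small $\var>0$ and $R=C_0\log(1/\var)$, set
\[
s=\sum_{\nu}\sigma_{e_\nu,q_\nu},\qquad
s^\nu=\sum_{d_p(x_{\nu'},x_\nu)\leqslant R}\sigma_{e_{\nu'},q_{\nu'}} .
\]
By \eqref{3.1}, these sections are bounded in every norm $\|\cdot\|_k$,
independently of $p$, $\var$ and the $q_\nu$. If $C_0$ is large, then
$|\delta_s-\delta_{s^\nu}|\leqslant\var$ on the ball $B(x_\nu,\rho)$.

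Let $A_\nu$ be the event that $\delta_{s^\nu}\leqslant2\var$ somewhere on this
ball. Fix a frame $e'$ at a point of the ball. Conditionally on all variables
except $q_\nu$, the jet $j_{e'}(s^\nu)$ has bounded density and lies in a fixed
bounded set. In this set, the $C\var$-neighborhood of $\Sigma$ has volume
$O(\var^{2n+2})$, since $\Sigma$ is algebraic of real codimension at least
$2n+2$. The ball has an $\var$-net with $O(\var^{-2n})$ points, and
$\delta_{s^\nu}$ is uniformly Lipschitz. Therefore $A_\nu$ has probability at
most $C\var^2$.

The event $A_\nu$ is independent of the family of all $A_{\nu'}$ with
$d_p(x_\nu,x_{\nu'})>2R$. The local lemma \cite{EL} says the following: if each
of finitely many events has probability at most $\theta$ and is independent of a
family containing all but at most $D\geqslant1$ of the others, and if
$4\theta D\leqslant1$, then with positive probability none of them occurs. Here
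$\theta D\leqslant C\var^2\log^{2n}(1/\var)$, so the lemma applies for some
$\var$ independent of $p$. We obtain a section $s=s_p$ with
$\delta_{s_p}\geqslant\var$ on $X$. This inequality passes to rescaled limits.
\end{proof}

We fix these sections $s_p$, and the sections $\wh s_p$ of Lemma \ref{l2.2}, for
the rest of the paper.

\section{The stable manifold of the Bochner Laplacian}\label{s4}

Let $\pr:T^*X^\C\to X^\C$ be the holomorphic cotangent bundle and $\theta$ its
tautological $1$-form. We equip $T^*X^\C$ with the holomorphic symplectic form
\begin{equation}\label{4.1}
\Omega=d\theta-\pr^*R^L ,
\end{equation}
and we identify $X^\C$ with the zero section. The principal symbol of the
Bochner Laplacian extends to the holomorphic function $H(\xi)=g(\xi,\xi)$.

The extension of $J$ splits $TX^\C$ into two $\om$-Lagrangian subbundles
$T^{(1,0)}$ and $T^{(0,1)}$. At a point $y\in X^\C$ choose linear coordinates
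$(z,w)$ on $T_yX^\C$ such that $T^{(0,1)}=\{z=0\}$ and $g,\om$ take the standard
forms in \eqref{2.1}. Writing covectors as $\alpha\cdot dz+\beta\cdot dw$, we
get linear coordinates $(z,w,\alpha,\beta)$ on $T_y(T^*X^\C)$. The
Cauchy-Riemann equations correspond to $\alpha=0$.

\begin{prop}\label{p4.1}
Near $X$ there is a complex submanifold $\mS\subset T^*X^\C$ of codimension $n$
containing the zero section, with a holomorphic retraction
$\varrho:\mS\to X^\C$, such that
\begin{equation}\label{4.2}
\Omega|_{\mS}=2\pi i\,\varrho^*\om .
\end{equation}
At each point $y$ of the zero section, $T_y\mS=\{\alpha=0\}$ and
$d\varrho_y(z,w,0,\beta)=(z-\beta/\pi,w)$.
\end{prop}

\begin{proof}
Let $V$ be the holomorphic vector field with $\Omega(V,\cdot)=\frac14dH$. It
vanishes on the zero section. On $T_y(T^*X^\C)$ we have
\[
\Omega=\sum_j\big(d\alpha_j\wedge dz_j+d\beta_j\wedge dw_j-\pi\,dz_j\wedge dw_j\big),
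\]
and the quadratic part of $H/4$ is $\alpha\cdot\beta$. The linearization $M$ of
$V$ at $y$ is therefore
\begin{equation}\label{4.3}
\dot z=-\beta,\qquad\dot w=-\alpha,\qquad
\dot\alpha=\pi\alpha,\qquad\dot\beta=-\pi\beta .
\end{equation}
It is diagonalizable with eigenvalues $0,\pi,-\pi$. Its kernel is $T_yX^\C$, and
its eigenspace for $-\pi$ is $E_-=\{(\beta/\pi,0,0,\beta)\}$.

We let $\mS$ be the union of the local stable manifolds of the points $y$, for
the flow $\phi_\tau$ of $V$ in real time. We recall their construction in order
to check that it is holomorphic. Locally in $y$, choose coordinates $u$ centered
at $y$ and holomorphic in $y$, in which $V=Mu+N(y,u)$ with $N=O(|u|^2)$. Write
$N=N_-+N_+$, where $N_-\in E_-$ and $N_+$ lies in the sum of the other two
eigenspaces. The small trajectories with
$\sup_{\tau\geqslant0}e^{\tau}|u(\tau)|<\infty$ are the solutions of
\[
u(\tau)=e^{-\pi\tau}b+\int_0^\tau e^{-\pi(\tau-\tau')}N_-(y,u(\tau'))\,d\tau'
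-\int_\tau^\infty e^{(\tau-\tau')M}N_+(y,u(\tau'))\,d\tau'
\]
with $b\in E_-$. The integrals define a holomorphic map on the Banach space of
continuous curves with this weighted norm, and it vanishes to second order at
$u=0$. By the implicit function theorem, for small $b$ there is a unique small
solution, and it is holomorphic in $(y,b)$.

Send $(y,b)$ to the initial point of this trajectory. At $b=0$ the differential
of this map is the inclusion of $T_yX^\C\oplus E_-=\{\alpha=0\}$. So its image
is a complex submanifold $\mS$, on which we put $\varrho=y$. By uniqueness, the
local pieces agree near the zero section. The formula for $d\varrho_y$ follows
from the description of $E_-$.

As $\tau\to+\infty$, the holomorphic maps $\phi_\tau|_{\mS}$ converge locally
uniformly to $\varrho$, and hence so do their derivatives. Since
$\phi_\tau^*\Omega=\Omega$, we get
$\Omega|_{\mS}=\varrho^*(\Omega|_{X^\C})=-\varrho^*R^L$, which is \eqref{4.2}.
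\end{proof}

We now attach to $\wh s_p$ a correspondence between $X^\C$ and the
complexification of $\CP^m$. The latter is
\[
Y=\{(t,a)\in\CP^m\times\CP^m:\ a\cdot t\neq0\},
\]
in which $\CP^m$ sits as $\{a=\ov t\,\}$. The form $\FS$ extends to $Y$ as
$\frac i{2\pi}d_td_a\log(a\cdot t)$. On the open set of pairs
$(x,a)\in X^\C\times\CP^m$ with $a\cdot\wh s_p(x)\neq0$, define holomorphic maps
\begin{equation}\label{4.4}
\Phi(x,a)=\frac{\nabla^{L^p}(a\cdot\wh s_p)}{p\,(a\cdot\wh s_p)}(x)\in T_x^*X^\C,
\qquad
\Psi(x,a)=\big([\wh s_p(x)],a\big)\in Y .
\end{equation}
Set
\begin{equation}\label{4.5}
\wh X=\Phi^{-1}(\mS),\qquad\mu=\varrho\circ\Phi:\wh X\to X^\C .
\end{equation}
These objects depend on $p$. The next identity holds exactly, for each $p$.

\begin{lemma}\label{l4.2}
On the smooth part of $\wh X$ we have $\Psi^*\FS=p\,\mu^*\om$.
\end{lemma}

\begin{proof}
Locally $\nabla^{L^p}=d+\Gamma$ with $d\Gamma=pR^L$, and
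$p\,\Phi^*\theta=d_x\log(a\cdot\wh s_p)+\Gamma$. By \eqref{4.1},
\[
p\,\Phi^*\Omega=d_ad_x\log(a\cdot\wh s_p)=2\pi i\,\Psi^*\FS .
\]
Restrict this to $\wh X$ and use \eqref{4.2}.
\end{proof}

\section{Construction of linear systems}\label{s5}

By \eqref{2.1} and \eqref{2.4}, the $(0,1)$-part of $\nabla s_p$ tends to zero
uniformly. A rescaled limit with $F(0)=0$ has surjective differential at $0$, by
Proposition \ref{p3.2}. Hence there is $\eta>0$ such that, for large $p$,
\begin{equation}\label{5.1}
\nabla^{1,0}s_p\ \text{ has a uniformly bounded right inverse on }\
\{|s_p|\leqslant5\eta\}.
\end{equation}
For $m=n$ this means that the set in \eqref{5.1} is empty.

We begin by computing the objects of Section \ref{s4} in rescaled charts. Write
covectors as $p^{-1}(\alpha\cdot dz+\beta\cdot dw)$. The coordinates
$(z,w,\alpha,\beta)$ are then $\sqrt p$ times the corresponding coordinates for
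$p=1$. So $\mS$ and $\varrho$ converge to their linearizations. By Proposition
\ref{p4.1}, on bounded sets and for large $p$,
\begin{equation}\label{5.2}
\mS=\{\alpha=Q_p(z,w,\beta)\},\qquad Q_p\to0,\qquad
\varrho\to(z-\beta/\pi,w),
\end{equation}
with $Q_p$ holomorphic. Along a sequence satisfying \eqref{2.4}, we get from
\eqref{2.1} that
\begin{equation}\label{5.3}
\Phi(z,w,a)\to\big(z,\ w,\ \partial_z\log(a\cdot F(z))-\pi w,\ 0\big),\qquad
\Psi(z,w,a)\to([F(z)],a),
\end{equation}
locally uniformly where $a\cdot F(z)\neq0$. All these maps are holomorphic, so
their derivatives converge too.

Suppose that $F(0)\ne0$ and put $a_0=\ov{[F(0)]}$. By \eqref{5.2} and
\eqref{5.3}, the equation of $\wh X$ converges to
$\pi w=\partial_z\log(a\cdot F(z))$. Restrict $(z,a)$ to a small fixed
neighborhood of $(0,a_0)$, and $w$ to a large fixed ball. For large $p$, the
implicit function theorem shows that this part of $\wh X$ is the graph of a
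holomorphic function $w=w_p(z,a)$. In the coordinates $(z,a)$ on $\wh X$,
\begin{equation}\label{5.4}
\Psi=\big(h_p(z,a),a\big),\qquad h_p(z,a)\to[F(z)],\qquad
\mu\to\Big(z,\frac1\pi\partial_z\log(a\cdot F(z))\Big).
\end{equation}

Next we parametrize the points of $\wh X$ which $\Psi$ sends to the real locus
$\CP^m\subset Y$.

\begin{lemma}\label{l5.1}
For large $p$ there is a smooth map $\gamma:\{|s_p|>\eta/2\}\to X^\C$ such that
$\wh s_p\circ\gamma$ has no zero and, with $u_p=[\wh s_p\circ\gamma]$, the map
$\wh\gamma=(\gamma,\ov{u_p})$ takes values in $\wh X$. Along every sequence of
frames centered in $\{|s_p|\geqslant\eta\}$ and satisfying \eqref{2.4},
\begin{equation}\label{5.5}
\gamma(z)\to\Big(z,\frac1\pi\partial_z\log|F(z)|^2\Big),\qquad
u_p(z)\to[F(z)]
\end{equation}
in $\cC^\infty$ on a neighborhood of $0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l2.2}, there is $R$ such that
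$\frac1\pi\big|\partial_z\log|F|^2(0)\big|\leqslant R-1$ for all rescaled limits
with $|F(0)|\geqslant\eta/2$. For $x\in X$ let $D_x\subset X^\C$ be the set
$\{z=0,\ |w|\leqslant R\}$ in a rescaled chart at $x$. It is the image of a ball
in $T_x^{(0,1)}$ under the complexified exponential map. So it does not depend
on the frame, and it varies smoothly with $x$.

Let $|s_p(x)|>\eta/2$. For large $p$, $\wh s_p$ has no zero on $D_x$. We solve
\begin{equation}\label{5.6}
\Phi\big(y,\ov{[\wh s_p(y)]}\big)\in\mS,\qquad y\in D_x .
\end{equation}
By \eqref{5.2} this is a system of $n$ complex equations in $w$. Along a
sequence satisfying \eqref{2.4}, it converges in $\cC^1$ to the affine system
$\partial_z\log|F|^2(0)-\pi w=0$. Hence, for large $p$, \eqref{5.6} has exactly
one solution $\gamma(x)$. This solution is interior and nondegenerate, so
$\gamma$ is smooth.

In the rescaled chart at a nearby point, the complexified exponential map
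converges to the Euclidean one. Thus the family of discs $D_x$ converges
smoothly to the family $\{z\}\times\{|w-\ov z|\leqslant R\}$. The implicit
function theorem with the parameter $z$ now gives \eqref{5.5}.
\end{proof}

The following proposition is the main step. It makes no assumption on the
singularities of $u_p$.

\begin{prop}\label{p5.2}
For large $p$ there are smooth complex structures $J'$ on $TX$ and $I'$ on
$u_p^*T\CP^m$, defined over $\{|s_p|>\eta\}$, such that $I'$ is compatible with
$\FS$ and
\begin{equation}\label{5.7}
du_p\circ J'=I'\circ du_p .
\end{equation}
As $p\to\infty$, they converge uniformly to $J$ and to the standard complex
structure of $\CP^m$, respectively.
\end{prop}

\begin{proof}
Fix $x$ with $|s_p(x)|>\eta$. Put $T=T_{\wh\gamma(x)}\wh X$ and
$U=T_{u_p(x)}\CP^m$. The tangent space of $Y$ at the real point
$\Psi(\wh\gamma(x))$ is $U\otimes_\R\C$. Define complex subspaces
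\[
K=\{v\in T:\ d\mu(v)\in T^{(0,1)}\},\qquad
K'=d\Psi(K)\subset U\otimes_\R\C .
\]
We use rescaled charts centered at $x$, along a sequence satisfying \eqref{2.4}.
By \eqref{5.4}, the $(1,0)$-component of $d\mu$ converges to $dz$. So $K$ has
dimension $m$ and converges to $\{dz=0\}$. Since $\partial_ah_p\to0$, the space
$K'$ also has dimension $m$, and it converges to $\{dt=0\}=T^{(0,1)}\CP^m$. By
this and \eqref{5.5}, the horizontal arrows in the diagram
\[
\begin{array}{ccc}
T_xX&\xrightarrow{\ \ d\wh\gamma\ \ }&T/K\\[4pt]
{\scriptstyle du_p}\big\downarrow&&\big\downarrow{\scriptstyle d\Psi}\\[4pt]
U&\xrightarrow{\qquad}&(U\otimes_\R\C)/K'
\end{array}
\]
are real isomorphisms for large $p$. The diagram commutes because
$\Psi\circ\wh\gamma=(u_p,\ov{u_p})$.

Define $J'$ and $I'$ by requiring the horizontal arrows to be complex linear.
They are smooth in $x$ and have the stated limits. The right vertical arrow is
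complex linear since $\Psi$ is holomorphic. This proves \eqref{5.7}.

The $(0,1)$-space of $I'$ is $K'$. As $T^{(0,1)}$ is Lagrangian for $\om$, Lemma
\ref{l4.2} shows that $\FS$ vanishes on $K'$. So $\FS$ is $I'$-invariant. It
tames $I'$ because $I'$ is close to the standard structure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\eta]$ and to $1$ on
$[2\eta,\infty)$. Let $\Pi(x)$ be the orthogonal projection of $\C^{m+1}$ onto
the line $u_p(x)$. We set
\begin{equation}\label{5.8}
\wt s_p=s_p+\chi(|s_p|)\,(\Pi s_p-s_p).
\end{equation}
By \eqref{5.5}, $\|\wt s_p-s_p\|_k\to0$ for all $k$. For large $p$, the sections
$\wt s_p$ and $s_p$ have the same zeros, and \eqref{5.1} holds for
$\nabla^{1,0}\wt s_p$. Also $\nabla^{0,1}\wt s_p\to0$. Therefore
$\nabla\wt s_p$ is onto on $\{|s_p|\leqslant5\eta\}$. This proves (i), and shows
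that all critical points of $f_p$ lie in $\{|s_p|>5\eta\}$. On
$\{|s_p|\geqslant2\eta\}$ we have $f_p=u_p$.

We turn to (ii). The $\FS$-compatible complex structures near the standard one
are parametrized by a ball in a vector space. Using a cutoff in this
parametrization, choose a compatible $I_p$ which is standard on
$\{|s_p|\leqslant3\eta\}$, equals $I'$ on $\{|s_p|\geqslant4\eta\}$, and
converges uniformly to the standard structure. Let $\Pi^{1,0}$ be the projection
onto its $(1,0)$-space.

An almost complex structure near $J$ is determined by its $(0,1)$-space, which
is the graph of a small complex linear map $\kappa:T^{(0,1)}\to T^{(1,0)}$.
Equation \eqref{1.2} is equivalent to
\begin{equation}\label{5.9}
\Pi^{1,0}df_p(v+\kappa v)=0\qquad\text{for all }v\in T^{(0,1)} .
\end{equation}
This is an affine condition on $\kappa$. We give smooth solutions which tend
uniformly to zero on each of three open sets covering $X$.
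\begin{itemize}
\item On $\{|s_p|>4\eta\}$, take the solution given by $J'$.
\item On $\{2\eta<|s_p|<5\eta\}$, the restriction of $\Pi^{1,0}df_p$ to
$T^{(0,1)}$ tends to zero. Its restriction to $T^{(1,0)}$ has a uniformly
bounded right inverse. Take the solution of minimal Hilbert-Schmidt norm.
\item On $\{|s_p|<3\eta\}$, take in the same way the minimal solution of
$\nabla\wt s_p(v+\kappa v)=0$. It makes $\nabla\wt s_p$ complex linear. Since
$I_p$ is standard there, it satisfies \eqref{5.9} off $B_p$.
\end{itemize}
If $m=n-1$, we add one open set for each $b\in B_p$. In a trivialization of
$L^p$, the section $\wt s_p$ is a chart centered at $b$, and $f_p$ is the
standard projection in it. The complex structure of this chart solves
\eqref{5.9}. At $b$ it tends to $J$, so it is as close to $J$ as required on a
small neighborhood depending on $p$. We glue all these solutions by a partition
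of unity which uses only the last one near $b$. This gives $J_p$ and proves
(ii).

For (iii), consider critical points $x_p$ of $f_p$, with frames at $x_p$
satisfying \eqref{2.4}. Then $F(0)\ne0$. By \eqref{5.5},
$\zeta=z\circ\gamma$ is a chart near $x_p$ for large $p$, and $\zeta(x_p)=0$. In
the coordinates $(z,a)$ of $\wh X$ we have $\wh\gamma=(\zeta,\ov{f_p})$. Hence
\eqref{5.4} gives \eqref{1.3} with $h=h_p$, and $\partial_ah_p\to0$.

Since $\|\partial_ah_p\|\leqslant\frac12$, the equation $t=h_p(\zeta,\ov t)$ has
at most one solution $t$ for each $\zeta$. So in this chart
\begin{equation}\label{5.10}
f_p^{-1}(t)=\{\zeta:\ h_p(\zeta,\ov t)=t\},
\end{equation}
which is a complex analytic set. Differentiating \eqref{1.3}, we find that
$df_p$ is $\partial_\zeta h_p$ followed by the inverse of the real automorphism
$v\mapsto v-\partial_ah_p(\ov v)$. Thus, on the fiber over $t$, the critical
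points of $f_p$ are those of the holomorphic map $h_p(\cdot,\ov t)$.

For $t=f_p(x_p)$, these holomorphic maps converge to $[F]$ near $0$. By
Proposition \ref{p3.2}, $[F]$ satisfies (G1), which is an open condition on
$r$-jets. So for large $p$ every critical point of $f_p$ is isolated among the
critical points of its fiber. The critical set is compact, and (iii) follows.
\end{proof}

\section{Proof of Theorems \ref{t1.2} and \ref{t1.5}}\label{s6}

The section $\wt s_p$ identifies $L^p$ with $f_p^*\cO(1)$ over $X\setminus B_p$.
Therefore
\begin{equation}\label{6.1}
p\,\om-f_p^*\FS\quad\text{is exact on }X\setminus B_p .
\end{equation}
We first take $m=n-1$ and show that the critical points are wrapped.

\begin{lemma}\label{l6.1}
Let $m=n-1$ and let $p$ be large. Every vector in $\Ker df_p$ is a limit of
vectors in $\Ker df_p$ based at regular points.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of nonzero vectors in $\Ker df_p$. In local
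coordinates it is the zero set of $(x,v)\mapsto(df_p)_x(v)$. We claim that this
map is a submersion along $\mathcal Z$. This is clear over regular points. If it
failed over critical points for a sequence $p\to\infty$, we could normalize $v$
and pass to a rescaled limit. By \eqref{5.5} the germ $[F]$ would violate (G2),
contrary to Proposition \ref{p3.2}. So $\mathcal Z$ is a manifold of real
dimension $2n+2$.

Let $\pr:\mathcal Z\to X$ be the projection. Suppose that a nonempty open set
$\mathcal Z'\subset\mathcal Z$ lies over the critical set. After shrinking
$\mathcal Z'$, we may assume that $df_p$ has constant real rank $2n-2-k$ on
$\pr(\mathcal Z')$, and that $f_p\circ\pr$ has constant rank on $\mathcal Z'$.
The second rank is at most the first. So the nonempty fibers of $f_p\circ\pr$ in
$\mathcal Z'$ are manifolds of dimension at least $k+4$. By Theorem
\ref{t1.4}(iii), each of them is contained in a finite union of spaces
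$\Ker(df_p)_x$ of dimension $k+2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Apply Theorem \ref{t1.4} with $m=n-1$ and $p$ large. The set $B_p$ is finite.
The form $\om$ tames $J_p$, so $J_p$ induces the symplectic orientation, and
(H1) holds. By \eqref{1.2} and the compatibility of $I_p$, the structure $J_p$
is $(\FS,f_p)$-compatible on $X\setminus B_p$. With Lemma \ref{l6.1} this gives
(H2).

The first half of (H3) is part of Theorem \ref{t1.4}(iii). The complement of the
critical points in a fiber $f_p^{-1}(t)\cup B_p$ is a smooth $J_p$-holomorphic
curve. Suppose that one of its components $C$ misses $B_p$. Then
$\ov C\subset X\setminus B_p$, and $\ov C\setminus C$ is a finite set of
critical points. By \eqref{5.10}, near each of them $\ov C$ is a union of
branches of a complex analytic curve. Normalizing these branches, we obtain a
smooth map from a closed oriented surface onto $\ov C$, which is an oriented
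diffeomorphism onto $C$ off a finite set. By \eqref{6.1} and Stokes' theorem,
\[
\int_Cp\,\om=\int_Cf_p^*\FS=0 .
\]
This is impossible, since $\om$ tames $J_p$. Hence (H3) holds and $(B_p,f_p)$ is
a hyperpencil.

Finally, $p\,\om$ represents $c_{f_p}$ by \eqref{6.1}, and it tames $J_p$. So it
belongs to the isotopy class determined by the hyperpencil.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.3}]
A hyperpencil gives a symplectic form by Gompf's theorem. Conversely, a
symplectic form can be perturbed to one with rational class and then scaled to
one with integral class. Theorem \ref{t1.2} applies to this form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}]
For $m=n$ the set $B_p$ is empty. A regular point is isolated in its fiber, and
a fiber has finitely many critical points. So the analytic sets \eqref{5.10} are
countable, hence discrete, and the fibers of $f_p$ are finite. An isolated zero
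of a holomorphic map between open subsets of $\C^n$ persists under small
perturbations. Applying this to $h_p(\cdot,\ov t)-t$, we see that $f_p$ is open.

By \eqref{1.2}, $df_p$ preserves the orientation at regular points and has rank
at most $2n-2$ at critical points. By \cite[Theorem 3.4.3]{Fe}, the image under
a $\cC^\infty$ map of the set where its rank is at most $k$ has Hausdorff
dimension at most $k$. So the compact set of critical values has dimension at
most $2n-2$. Over its complement $f_p$ is a proper local diffeomorphism, hence a
covering. Its degree is $\int_Xf_p^*\FS^n=p^n\int_X\om^n$, by \eqref{6.1}.

For $0<\tau\leqslant1$ the closed forms $(1-\tau)f_p^*\FS+\tau p\,\om$ tame
$J_p$, so they are symplectic. They are cohomologous by \eqref{6.1}, and
therefore isotopic by Moser's theorem.
\end{proof}

\end{document}
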